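# The two-matrix model with analytic potentials at arbitrary coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the convergent Hermitian two-matrix model with Itzykson–Zuber–Harish-Chandra interaction and real-analytic potentials, without smallness or convexity assumptions. Both equilibrium measures are shown to live on finitely many intervals. The mixed resolvent is the exponential of a line integral along the Brownian bridge that joins the two matrices, and its zero set solves Matytsin's complex Burgers equation. When both measures are regular and supported on one interval, the spectral curve is a sphere. If a strict variational inequality also holds, the correlators have a topological expansion to all orders, and the biorthogonal polynomials have Szegő asymptotics. All these hypotheses are verified for uniformly convex models.

**Contents.** 1. Introduction. 2. Biorthogonal polynomials and total positivity. 3. The mixed resolvent. 4. The spectral curve. 5. Large $N$ expansion. A. Extreme eigenvalues. B. Convex potentials.

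## 1 Introduction

The large $N$ behaviour of one Hermitian matrix with a real-analytic potential is known in detail. The picture consists of the following facts:

- the equilibrium measure lives on finitely many intervals [DKM];
- its resolvent continues to a Riemann surface, which is a sphere when there is one interval;
- in the off-critical one-interval case the correlators expand in powers of $N^{-2}$ [APS, BG];
- the orthogonal polynomials have strong asymptotics [DKMVZ].

The standard model of two coupled Hermitian matrices of size $N$ is the Itzykson–Zuber–Harish-Chandra (IZHC) model

$$
\frac1{Z_N}\,e^{-N\operatorname{Tr}\,(V_1(M_1)+V_2(M_2)-M_1M_2)}\,dM_1\,dM_2 .\tag{1-1}
$$

Any nonzero real coupling constant in front of $M_1M_2$ can be absorbed into $M_2$.

Bertola, Gekhtman and Szmigielski [BGS1] identified what obstructs the analysis of (1-1): the size of its Riemann–Hilbert problem grows with the degrees of the potentials. They asked whether real-analytic potentials could be treated, and they introduced the Cauchy model, for which the size is always three. Here we return to (1-1) and treat real-analytic potentials directly. We use no Riemann–Hilbert problem for the polynomials. What we retain from [BGS1] is total positivity.

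The topological expansion of (1-1) was computed for formal integrals by Eynard [Ey] and by Chekhov, Eynard and Orantin [CEO]. For the convergent integral, the leading order was found by Matytsin [Ma] and proved by Guionnet and Zeitouni [GZ] and Guionnet [Gu]. Higher orders are known for small perturbations of decoupled models [GM, MS, FG]. A steepest descent analysis exists when one potential is an even quartic and the other an even polynomial [DK, DKMo]. The expansions of [BGK] require an explicit analytic interaction between eigenvalues and do not cover the IZHC integral.

Our results are the following.

1. For all confining real-analytic potentials, both equilibrium measures have continuous densities supported on finitely many intervals (Theorem 3.1).
2. In the same generality, the mixed resolvent has an exponential representation, and its zeros give the solution of Matytsin's equation (Theorems 3.2 and 3.3).
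3. If both measures are regular and one-cut, the spectral curve has genus zero (Theorem 4.1).
4. If the model is moreover off-critical, the cumulants of traces have a topological expansion to all orders (Theorem 5.1). The biorthogonal polynomials then have strong asymptotics off the supports (Corollary 5.1).
5. The hypotheses of 3 and 4 hold whenever $\inf V_1''$ and $\inf V_2''$ are positive with product greater than $1$ (Proposition B.1).

Section 2 derives concentration from total positivity. Section 3 studies the mixed resolvent, and Section 4 builds the spectral curve from it. Section 5 proves the expansion. Appendix A confines the extreme eigenvalues, and Appendix B treats convex potentials.

**Remark 1.1.** We do not obtain expansions in the multi-cut case or asymptotics on the supports. We expand the derivatives of $\ln Z_N$ with respect to the potentials, but not $\ln Z_N$ itself.

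## 2 Biorthogonal polynomials and total positivity

The following assumption is in force throughout.

**Assumption 2.1.** The potentials $V_1,V_2$ are real-analytic on $\mathbb R$, and $V_j(x)/x^2\to+\infty$ as $|x|\to\infty$.

**Lemma 2.1.** *There is $R_0$ such that the density of $L=\max(\|M_1\|,\|M_2\|)$ is at most $e^{-Nl^2}$ at every $l\ge R_0$.*

**Proof.** In eigenvalue coordinates the interaction is $\int_{U(N)}e^{N\operatorname{Tr}M_1UM_2U^\dagger}dU$. Suppose that $L=|x|$ for an eigenvalue $x$ of $M_1$, and move $x$ to $x'\in[-1,1]$. The logarithm of the interaction changes by at most $NL(L+1)$. The factor $\prod_i(x-x_i)^2$ is at most $(2L)^{2N}$, whereas $\int_{-1}^1\prod_i(x'-x_i)^2dx'\ge4^{-N}$, as for any monic polynomial of degree $N-1$. Integrating over $x'$ and the other eigenvalues bounds the density by $C^N(2l)^{2N}e^{Nl(l+1)}\max_{j,\pm}e^{-NV_j(\pm l)}$. **Q.E.D.**

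We fix $R>R_0$ and restrict the model to $L\le R$. This changes probabilities, and moments of polynomially bounded observables, by exponentially small amounts. We write $\mathbb P_n$ for the restricted model with matrices of size $n$ and the same factor $N$ in the exponent. Unless stated otherwise, $n=N$.

Put $U_j(x)=V_j(x)-x^2/2$. Join the two matrices by

$$
B_s=(1-s)M_1+sM_2+B^0_s,\qquad 0\le s\le1,
$$

where $B^0$ is an independent Hermitian Brownian bridge whose entries have variance $s(1-s)/N$. Then $B$ is a Hermitian Brownian motion, started from Lebesgue measure and weighted by $e^{-N\operatorname{Tr}U_1(B_0)-N\operatorname{Tr}U_2(B_1)}$. By the Gaussian norm bound and Lévy's maximal inequality, $s\mapsto B_s$ is bounded and equicontinuous in operator norm, in probability and uniformly in $N$.

By Dyson's theorem the eigenvalue paths of $B$ have the law

$$
\frac1{\mathcal Z_n}\mathbf 1\{\xi_1<\dots<\xi_n\}\,\Delta(\xi(0))\,\Delta(\xi(1))\prod_{i=1}^ne^{-NU_1(\xi_i(0))-NU_2(\xi_i(1))}\,\mathcal W(d\xi_i).\tag{2-1}
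$$

Here $\Delta$ is the Vandermonde determinant. The measure $\mathcal W$ describes Brownian motion with variance $s/N$, started from Lebesgue measure, with both endpoints restricted to $[-R,R]$.

Let $p_k,q_k$ be the monic biorthogonal polynomials for the weight $\sqrt{N/2\pi}\,e^{-N(V_1(x)+V_2(y)-xy)}$ on $[-R,R]^2$, and let $h_k$ be the pairing of $p_k$ with $q_k$. The formulas of Karlin–McGregor and Andréief give

$$
\mathcal Z_n=h_0\cdots h_{n-1},\qquad p_n(x)=\mathbb E_n\det(x-M_1).\tag{2-2}
$$

The next two propositions hold for all continuous potentials.

**Proposition 2.1** (compare [EM, BGS2]). *The zeros of $p_n$ are simple, lie in $(-R,R)$, and interlace with those of $p_{n+1}$. The same holds for $q_n$.*

**Proof.** The kernel $e^{Nxy}$ is totally positive. Hence the functions $\int y^ke^{Nxy-NV_2(y)}dy$, $k<n$, form a Chebyshev system. Every real combination of $p_n$ and $p_{n+1}$ is orthogonal to them, so it changes sign at least $n$ times in $(-R,R)$. The Hermite–Kakeya theorem gives the interlacing. **Q.E.D.**

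**Proposition 2.2.** *We have $h_n\le R^2h_{n-1}$. For every real Lipschitz function $f$,*

$$
\ln\mathbb E_n\exp\big(\operatorname{Tr}f(M_j)-\mathbb E_n\operatorname{Tr}f(M_j)\big)\le\tfrac12R^2\|f'\|_\infty^2 .\tag{2-3}
$$

**Proof.** Expand $xp_n=p_{n+1}+\alpha_0p_n+\alpha_1p_{n-1}+\cdots$. Multiply the weight by $e^{tx}$ and differentiate the orthogonality relations at $t=0$. This gives $\partial_tp_n=-\alpha_1p_{n-1}-\cdots$, and so $\operatorname{Var}\operatorname{Tr}M_1=\alpha_1$ by (2-2).

By interlacing, $p_n/p_{n+1}$ is the Stieltjes transform of a probability measure on $[-R,R]$. Its expansion at infinity shows that this measure has variance $\alpha_1$. Thus $\operatorname{Var}\operatorname{Tr}M_j\le R^2$. Sylvester's identity gives $h_n/h_{n-1}=\operatorname{Cov}(\operatorname{Tr}M_1,\operatorname{Tr}M_2)\le R^2$.

Now impose the ordering in (2-1) only at the times $k2^{-m}$. The joint density at these times is log-supermodular. By the FKG inequality [KR], increasing functions are positively correlated. These laws converge to (2-1) in total variation as $m\to\infty$, so the property persists.

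If $\|f'\|_\infty\le1$, both $\operatorname{Tr}M_j\pm\operatorname{Tr}f(M_j)$ are increasing in the ordered eigenvalues. Their covariance is nonnegative, which means $\operatorname{Var}\operatorname{Tr}f(M_j)\le\operatorname{Var}\operatorname{Tr}M_j\le R^2$. This device is due to Newman [Ne]. The bound also holds for the potentials $V_j-tf/N$, and integrating it twice in $t$ gives (2-3). **Q.E.D.**

We say that random measures converge *overwhelmingly* if, for each weak neighbourhood of the limit, they lie outside it with probability at most $e^{-cN^2}$ for large $N$.

**Proposition 2.3** (compare [Gu]). *For $n=N$ and $n=N-1$, the spectral measure of $M_j$ converges overwhelmingly to a measure $\mu_j$ with support $S_j\subset[-R_0,R_0]$.*

**Proof.** By [GZ, Theorem 1.1], $N^{-2}$ times the logarithm of the IZHC integral converges whenever the two spectra are uniformly bounded and their empirical measures converge. The limit is therefore a continuous function of the two measures. By the one-matrix large deviation principle [BAG] and Varadhan's lemma, $\Lambda_N(t)=N^{-2}\ln\mathbb E\,e^{tN\operatorname{Tr}f(M_j)}$ converges for every $t$.

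For Lipschitz $f$ we have $0\le\Lambda_N''\le C$, so $\Lambda_N'(0)$ converges. Now apply (2-3). Finally, $\mathbb P_{N-1}$ has density $e^{O(N)}$ with respect to the model in which $N$ is replaced by $N-1$. **Q.E.D.**

## 3 The mixed resolvent

Define

$$
W_j(x)=\int\frac{d\mu_j(\lambda)}{x-\lambda},\qquad Y=V_1'-W_1,\qquad X=V_2'-W_2 .
$$

Fix a connected complex neighbourhood $\mathcal N$ of $[-R,R]$ on which both potentials are holomorphic. For a function holomorphic near a contour around the convex hull of $S_j$, let $\Pi_j$ denote its Cauchy component that is holomorphic outside the contour and vanishes at infinity. The projection $\Pi_1$ acts in $x$, and $\Pi_2$ in $y$.

### 3.1 Loop equations and regularity

Let $M$ be a random Hermitian matrix with density $e^{-N\mathcal V(M)}$ and eigenvalues $\lambda_i$. For a matrix-valued function $\Theta(M)$, integration by parts gives

$$
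\mathbb E\operatorname{div}\Theta=N\,\mathbb E\operatorname{Tr}(\Theta\,\nabla\mathcal V),\qquad
\operatorname{div}(\phi(M)C)=\sum_{i,k}\frac{\phi(\lambda_i)-\phi(\lambda_k)}{\lambda_i-\lambda_k}\,C_{kk}.\tag{3-1}
$$

Here $C$ is a constant matrix, written in the eigenbasis of $M$. When $M=M_j$ we take $\phi$ supported in $(-R,R)$, so there are no boundary terms.

For $0<s\le1$ define a random measure $\hat\sigma_s$ on $\mathbb R^2$ by

$$
\iint\phi(\lambda)\psi(\xi)\,d\hat\sigma_s=\frac1n\,\mathbb E_n\big[\operatorname{Tr}\phi(M_1)\psi(B_s)\,\big|\,B_s\big].
$$

**Lemma 3.1.** *For $n=N$ and $n=N-1$, the measure $\hat\sigma_s$ converges overwhelmingly to a deterministic measure $\sigma_s$. Put*

$$
H_s(x,z)=1-s\iint\frac{d\sigma_s(\lambda,\xi)}{(x-\lambda)(z-\xi)},\qquad Z_s(x)=(1-s)x+sY(x).
$$

*Then $(z-Z_s(x))H_s(x,z)$ extends holomorphically in $x$ across $S_1$.*

**Proof.** Consider a deterministic sequence of values of $B_s$ with $N^{-1}\operatorname{Tr}B_s^2$ bounded, along which the spectral measure of $M_1$ converges to $\mu_1$ in conditional probability. By Proposition 2.3 and Markov's inequality, it suffices to show that all such sequences give the same limit for $\hat\sigma_s$.

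Given $B_s$, the potential of $M_1$ is $\operatorname{Tr}\,(U_1(M_1)+(M_1-B_s)^2/2s)$. Apply (3-1) to $\phi(M_1)(z-B_s)^{-1}$ with $z\notin\mathbb R$. Every limit point $\sigma$ satisfies

$$
\iint\left[\int\frac{\phi(\lambda)-\phi(\lambda')}{\lambda-\lambda'}\,d\mu_1(\lambda')-\phi(\lambda)\Big(U_1'(\lambda)+\frac{\lambda-\xi}s\Big)\right]\frac{d\sigma}{z-\xi}=0 .\tag{3-2}
$$

Taking $\phi(\lambda)=(x-\lambda)^{-1}$ on $S_1$ shows that $(z-Z_s)H_s$ is holomorphic across $S_1$.

When $|\operatorname{Im}z|$ is large, $H_s$ is close to $1$ on and outside a contour around the convex hull of $S_1$. Also $(1-Z_s/z)H_s$ is close to $1$ on this contour, hence inside it. Therefore $\ln H_s=-\Pi_1\ln(1-Z_s/z)$, and this determines $\sigma$. **Q.E.D.**

Let $\nu_s$ be the second marginal of $\sigma_s$, that is, the limiting spectral measure of $B_s$, and let $G_s$ be its Stieltjes transform. The measures $\nu_s$ have uniformly bounded supports and depend continuously on $s$, with $\nu_0=\mu_1$ and $\nu_1=\mu_2$. For $0<s<1$, $\nu_s$ is a free convolution with a semicircle law, so it has a bounded density $\varrho_s$ [Bi].

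Exchanging $(M_1,s)$ with $(M_2,1-s)$ gives a measure $\widetilde\sigma_s$ and a function $\widetilde H_s(z,y)$. The **mixed resolvent** is

$$
H(x,y)=H_1(x,y)=\widetilde H_0(x,y)=1-\lim_{N\to\infty}\frac1N\,\mathbb E\operatorname{Tr}\frac1{x-M_1}\frac1{y-M_2}.
$$

For $s=1$, equation (3-2) reads

$$
P(x,y):=(y-Y(x))H(x,y)=y-V_1'(x)+\iint\frac{V_1'(x)-V_1'(\lambda)}{(x-\lambda)(y-\xi)}\,d\sigma_1 .\tag{3-3}
$$

Thus $P$ is holomorphic on $\mathcal N\times(\mathbb C\setminus S_2)$. Likewise $\widetilde P=(x-X(y))H$ is holomorphic on $(\mathbb C\setminus S_1)\times\mathcal N$. By Hartogs' theorem,

$$
E(x,y):=(x-X(y))(y-Y(x))H(x,y)\tag{3-4}
$$

extends holomorphically to $\mathcal N\times\mathcal N$. For formal models this factorization is known from [Ey, EO].

**Theorem 3.1.** *Each $W_j$ extends continuously to the closed upper half-plane. Each $\mu_j$ has a continuous density $\rho_j$, analytic outside a finite set. The support $S_j$ is a finite union of intervals.*

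**Proof.** Fix $x_0\in S_1$. The cluster set of $Y$ at $x_0$ from the upper half-plane is compact and connected in the Riemann sphere. We have $P(x,Y(x))=0$ when $Y(x)\notin S_2$, and $E(x,Y(x))=0$ when $Y(x)\in\mathcal N$.

Since $P=y+O(1)$, infinity is not a cluster value and $P(x_0,\cdot)\not\equiv0$. Since $X$ is not constant, $E(x_0,\cdot)\not\equiv0$ as well. The cluster set is therefore finite, hence a single point.

Near that point $Y$ is a root of a Weierstrass polynomial, so it is given by a convergent Puiseux series in $x-x_0$. The same is true of $\pi\rho_1=\operatorname{Im}Y(x+i0)$ on either side of $x_0$. Compactness of $S_1$ finishes the proof. **Q.E.D.**

### 3.2 An exponential formula

**Theorem 3.2.** *If $x$ and $z$ lie in the same open half-plane, upper or lower, then*

$$
H_s(x,z)=\exp\int_0^sG_t'\Big(x+\frac ts(z-x)\Big)dt .\tag{3-5}
$$

*In particular $H(x,y)=\exp\int_0^1G_t'((1-t)x+ty)\,dt$ for $x,y$ in the same half-plane. Whenever $x$, $y$ and $z=(1-s)x+sy$ are all non-real,*

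$$
H(x,y)=H_s(x,z)\,\widetilde H_s(z,y).\tag{3-6}
$$

**Proof.** Given $M_1$, the process $B$ is a Brownian motion with drift

$$
\beta=\frac{\mathbb E[M_2\mid B_s]-B_s}{1-s}.
$$

The matrix $\mathbb E[M_2\mid B_s]$ is the gradient of a convex, conjugation-invariant function of $B_s$, namely a multiple of a logarithmic Laplace transform. It therefore commutes with $B_s$, and its eigenvalues are ordered in the same way as those of $B_s$.

Put
$$
Q=(x-M_1)^{-1},\qquad T=(z-B_s)^{-1},\qquad w=\tfrac1N\operatorname{Tr}T,\qquad k=\tfrac1N\operatorname{Tr}QT .
$$
Write $\doteq$ for equality of expectations. Itô's formula gives

$$
\partial_sk\doteq\tfrac1N\operatorname{Tr}(QT^2\beta)-w\,\partial_zk .
$$

Given $M_1$, the potential of $B_s$ has gradient $(B_s-M_1)/s-\beta$. Apply (3-1) in $B_s$ to $T^2Q$, whose divergence is $-N^2\partial_z(wk)$. Since $\beta$ commutes with $T$, we obtain

$$
\tfrac1N\operatorname{Tr}(QT^2\beta)\doteq\partial_z(wk)-\frac1s\big((z-x)\partial_zk+k+\partial_zw\big).
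$$

Eliminating the drift leaves the exact identity

$$
\Big(\partial_s+\frac{z-x}s\,\partial_z\Big)(1-sk)\doteq(\partial_zw)\,(1-sk).
$$

Integrate it along a straight line issuing from $x$ at time $0$. All terms are bounded there, and $\partial_zw\to G_s'(z)$ in probability. The limit is a linear integral equation whose solution is (3-5).

The symmetric formula for $\widetilde H_s$ contains the integral from $s$ to $1$. This proves (3-6) for $x,y$ in the same half-plane. The identity then continues analytically to the region where $\operatorname{Re}x$ and $\operatorname{Re}y$ are large. That region meets each of the six convex domains in which $x,y,z$ are non-real, so (3-6) holds on all of them. **Q.E.D.**

### 3.3 The zero set and the Burgers equation

Let

$$
\mathcal O=\{(x,y):\ x\notin S_1,\ y\notin S_2,\ H(x,y)=0\},\qquad
\mathcal O^+=\mathcal O\cap\{\operatorname{Im}x<0<\operatorname{Im}y\}.
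$$

**Theorem 3.3.**

1. *Every non-real point of $\mathcal O$ belongs to $\mathcal O^+$ or to its complex conjugate.*
2. *For $0<s<1$ and $\xi\in\mathbb R$, the function $\Phi(v)=H(\xi-sv,\ \xi+(1-s)v)$ has at most one zero $v=f(s,\xi)$ in the upper half-plane, and this zero is simple.*
3. *The set $\Omega$ of points $(s,\xi)$ where $f$ exists is open, and $\mathcal O^+$ is a smooth curve homeomorphic to $\Omega$. The function $f$ is real-analytic on $\Omega$ and satisfies $\partial_sf+f\,\partial_\xi f=0$. The density $\varrho_s$ equals $\pi^{-1}\operatorname{Im}f$ on $\Omega$ and vanishes elsewhere.*

**Proof.** Part 1 follows from (3-5), together with Hurwitz's theorem when one coordinate is real.

Fix $s$, and let $r(x,\xi)=\int(x-\lambda)^{-1}\sigma_s(d\lambda\mid\xi)$. View the eigenvalues of $\mathbb E[M_2\mid B_s]$ as a function of the quantile variable. This function is bounded and monotone, and it converges weakly because $\widetilde\sigma_s$ exists. Hence it converges in $L^1$. The drift therefore has a strong limit $\beta(\xi)$, which is real.

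Applying (3-1) in $B_s$ to $TQ$ and passing to the limit gives

$$
G_s(z)\int\frac{r(x,\xi)}{z-\xi}\,d\nu_s(\xi)=\int\left[\Big(\frac{\xi-x}s-\beta(\xi)\Big)r(x,\xi)+\frac1s\right]\frac{d\nu_s(\xi)}{z-\xi}.
$$

The map $\xi\mapsto r(\cdot,\xi)\varrho_s(\xi)$ is bounded, with values in the Bergman space of any relatively compact open subset of $\mathbb C\setminus\mathbb R$. So for almost every $\xi$ the limits $H_s^\pm(x)=H_s(x,\xi\pm i0)$ exist locally uniformly in $x$ and obey the Sokhotski–Plemelj formula. The same holds for $\widetilde H_s$.

Put $f_\pm=\beta(\xi)+G_s(\xi\pm i0)$, so that $\operatorname{Im}f_\pm=\mp\pi\varrho_s(\xi)$. The jump of the last identity across the real axis is

$$
(x-\xi+sf_+)H_s^+(x)=(x-\xi+sf_-)H_s^-(x).
$$

Take $x=\xi-sv$ and $y=\xi+(1-s)v$ with $\operatorname{Im}v>0$. By (3-6),

$$
\Phi(v)=H_s^+(x)\widetilde H_s^+(y)=\frac{v-f_-}{v-f_+}\,H_s^-(x)\,\widetilde H_s^+(y).
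$$

By (3-5) and its counterpart for $\widetilde H_s$, the last two factors are locally uniform limits of zero-free functions. They are not identically zero, since $\Phi(v)\to1$ as $v\to i\infty$. So they are zero-free.

Thus, for almost every $\xi$, the function $\Phi$ has the single simple zero $f_-$ if $\varrho_s(\xi)>0$, and no zero otherwise. Zeros persist with their total multiplicity under small changes of $\xi$. This proves part 2 for every $\xi$, and also the formula for $\varrho_s$.

Each point of $\mathcal O^+$ arises from exactly one pair $(s,\xi)$, determined by where the segment from $x$ to $y$ meets the real axis. The remaining claims follow from the implicit function theorem and differentiation of $H(\xi-sf,\xi+(1-s)f)=0$. **Q.E.D.**

## 4 The spectral curve

**Assumption 4.1** (regular one-cut case). For $j=1,2$ we have $S_j=[a_j,b_j]$, and $\rho_j(x)\ge c\sqrt{(x-a_j)(b_j-x)}$ on $S_j$ for some $c>0$.

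Write $Y_\pm$ and $X_\pm$ for the boundary values of $Y$ and $X$. Thus $\operatorname{Im}Y_\pm=\pm\pi\rho_1$ and $\operatorname{Im}X_\pm=\pm\pi\rho_2$.

**Lemma 4.1.** *Under Assumption 4.1 the following statements hold, as do those obtained by exchanging the two matrices.*

1. *$Y(a_1)<a_2$, $Y(b_1)>b_2$, and $E$ has no zero on $S_1\times S_2$.*
2. *For $x$ in a complex neighbourhood of $S_1$, the function $P(x,\cdot)$ has exactly two zeros in $\mathbb C\setminus S_2$, counted with multiplicity. They are $Y(x)$ and a second zero $Y^*(x)$, and both stay away from $S_2$.*
3. *The functions $Y+Y^*$ and $(Y-Y^*)^2$ are holomorphic near $S_1$. The latter has simple zeros at $a_1$ and $b_1$, and no others.*

**Proof.** The jump of $H=P/(y-Y)$ across $S_1$ gives

$$
P(x,y)=(y-Y_+(x))(y-Y_-(x))\,r(x,y),\tag{4-1}
$$

where now $r(x,y)=\int(y-\xi)^{-1}\sigma_1(d\xi\mid x)$. This holds for almost every $x\in S_1$. By continuity and weak compactness it holds for every $x\in S_1$, with $r(x,\cdot)$ the Stieltjes transform of a probability measure on $S_2$. In particular $r\ne0$ off $S_2$.

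Define

$$
\Theta(x,y)=(x-X(y))\,r(x,y)=\frac{E(x,y)}{(y-Y_+(x))(y-Y_-(x))}.\tag{4-2}
$$

For interior $x$, the two expressions show that $\Theta$ is holomorphic in $y\in\mathcal N$ and real for real $y$. By Cauchy's formula the same holds for all $x\in S_1$, and $\Theta$ is jointly continuous.

We claim that $\Theta\neq0$ on $S_1\times S_2$. Suppose that $\Theta(x,\cdot)$ has a zero of order $m\ge1$ at an interior point $y_0$ of $S_2$. Then $r\sim c(y-y_0)^m$ in the upper half-plane, and $c$ is non-real because $X_+(y_0)$ is. This contradicts $\operatorname{Im}r<0$.

As $y\downarrow b_2$, the function $r$ stays bounded below. The lower bound on $\rho_2$ gives $X(y)-X(b_2)\ge c\sqrt{y-b_2}$. Hence $|\Theta(x,y)|\ge c'\sqrt{y-b_2}$, which excludes a zero at $b_2$. The point $a_2$ is treated in the same way.

Since $\operatorname{Im}r\le0<\operatorname{Im}X_+$ on the upper side of $(a_2,b_2)$, we have $\Theta<0$ on $S_1\times S_2$. Letting $y\downarrow b_2$ and $y\uparrow a_2$ in (4-2) gives $X(b_2)\ge b_1$ and $X(a_2)\le a_1$. Symmetrically, $Y(b_1)\ge b_2$ and $Y(a_1)\le a_2$.

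Suppose that $Y(b_1)=b_2$. Then $E(b_1,b_2)=0$. The symmetric version of (4-2) forces $X(b_2)=b_1$, and so $E(x,b_2)=O((x-b_1)^2)$. But (4-2) gives $|E(x,b_2)|\ge c\rho_1(x)^2\ge c'(b_1-x)$ for $x\in S_1$ near $b_1$, a contradiction. The other endpoints are similar, and part 1 follows.

By part 1, $P$ has no zeros near $S_1\times S_2$. Part 2 then follows from (4-1), the estimate $P=y+O(1)$, and Rouché's theorem. Symmetric functions of the two zeros are holomorphic in $x$. On $S_1$ we have $(Y-Y^*)^2=-4\pi^2\rho_1^2$, which gives part 3. **Q.E.D.**

Near $S_1$, the curve $P=0$ is therefore a smooth annulus that covers a neighbourhood of $S_1$ twice. The circle $\gamma_1$ lying over $S_1$ divides it into two sides. One side is the graph of $Y$. The other is the graph of $Y^*$, which is exactly the part of $\mathcal O$ with $x$ near $S_1$. The curve $\widetilde P=0$ gives a circle $\gamma_2$ and a function $X^*$ in the same way.

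Let $D_j=(\mathbb C\cup\{\infty\})\setminus S_j$, and identify $D_1$, $D_2$ near the cuts with the graphs of $Y$, $X$. The **spectral curve** is the disjoint union

$$
\Gamma=D_1\cup\gamma_1\cup\mathcal O\cup\gamma_2\cup D_2 ,
$$

with the two annuli as charts along $\gamma_1$ and $\gamma_2$.

**Theorem 4.1.** *Under Assumption 4.1, $\Gamma$ is a compact Riemann surface of genus zero.*

**Proof.** By Lemma 4.1, and since $H\to1$ at infinity, the set $\mathcal O\cup\gamma_1\cup\gamma_2$ is compact. By Theorem 3.3, $\mathcal O$ is smooth at its non-real points.

At a real point of $\mathcal O$ we have $\iint(x-\lambda)^{-1}(y-\xi)^{-1}d\sigma_1=1$. This forces either $x>b_1,\ y>b_2$, or $x<a_1,\ y<a_2$. In each of these quadrants the two partial derivatives of the integral are nonzero and have the same sign. So the real points in each quadrant form a smooth decreasing arc. By Lemma 4.1, the right arc joins $(b_1,Y(b_1))$ to $(X(b_2),b_2)$, and the left arc joins $(a_1,Y(a_1))$ to $(X(a_2),a_2)$.

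The closure of $\mathcal O^+$ is thus a compact surface bounded by one circle. This circle consists of the two arcs, half of $\gamma_1$ and half of $\gamma_2$. The surface has no closed component, since it lies in $\mathbb C^2$. Its interior is homeomorphic to the planar set $\Omega$. Hence it is a disc.

Gluing this disc to its conjugate along the two arcs shows that $\mathcal O$ is an annulus. Attaching the discs $D_1$ and $D_2$ gives a sphere. **Q.E.D.**

Let $\zeta$ be the global coordinate on $\Gamma$ whose restrictions $\zeta_j$ to $D_j$ satisfy $\zeta_1(x)=x+O(1)$ at infinity and $\zeta_2(\infty)=0$.

**Remark 4.1.** For polynomial potentials, $x$ and $y$ are meromorphic on $\Gamma$ with poles only at $\zeta=0,\infty$. They are therefore Laurent polynomials in $\zeta$. This is the genus zero ansatz of [Ey], here derived for the convergent integral.

## 5 Large $N$ expansion

As in the one-matrix case, we need a strict variational inequality that keeps single eigenvalues near the supports. Let $e(s)=\max\operatorname{supp}\nu_s$ and $g_j(x)=\int\ln|x-\lambda|\,d\mu_j(\lambda)$. Call a path $\xi\in H^1[0,1]$ *admissible* if $\xi\ge e$. By (2-1), the cost of adding such a path on top of the others is

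$$
\mathcal A(\xi)=(U_1-g_1)(\xi(0))+(U_2-g_2)(\xi(1))+\frac12\int_0^1\dot\xi^{\,2}\,ds .
$$

**Assumption 5.1** (off-criticality). Every admissible minimizer of $\mathcal A$ has $\xi(0)=b_1$ and $\xi(1)=b_2$. The corresponding statement holds for the reflected potentials $V_j(-x)$.

**Proposition 5.1.** *Under Assumptions 4.1 and 5.1, for every $\epsilon>0$ the spectra of $M_1,M_2$ lie within $\epsilon$ of $S_1,S_2$, except with probability $O(e^{-cN})$.*

The proof is in Appendix A. We write $\kappa$ for joint cumulants.

**Theorem 5.1.** *Let Assumptions 2.1, 4.1 and 5.1 hold. Let each of $T_1,\dots,T_d$ be of the form $\operatorname{Tr}\phi(M_1)$ or $\operatorname{Tr}\psi(M_2)$, except that one of them may be $\operatorname{Tr}\phi(M_1)\psi(M_2)$. The test functions are continuous, of polynomial growth, and holomorphic near the respective supports. Then there are constants $C_g$ such that, for every $m$,*

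$$
\kappa(T_1,\dots,T_d)=\sum_{g=0}^{m-1}N^{2-2g-d}\,C_g+O(N^{2-2m-d}).\tag{5-1}
$$

*In particular, centred linear statistics are asymptotically jointly Gaussian. Their covariance is determined by*

$$
\begin{aligned}
\operatorname{Cov}\Big(\operatorname{Tr}\frac1{x-M_j},\operatorname{Tr}\frac1{x'-M_j}\Big)&\to\frac{\zeta_j'(x)\zeta_j'(x')}{(\zeta_j(x)-\zeta_j(x'))^2}-\frac1{(x-x')^2},\\
\operatorname{Cov}\Big(\operatorname{Tr}\frac1{x-M_1},\operatorname{Tr}\frac1{y-M_2}\Big)&\to-\frac{\zeta_1'(x)\zeta_2'(y)}{(\zeta_1(x)-\zeta_2(y))^2}.
\end{aligned}\tag{5-2}
$$

### 5.1 Inverting the linearized loop equations

Map $D_j$ conformally onto the exterior of the unit disc, fixing infinity. Let $K_j(r)$ be the closed region where the image has modulus at least $e^r$. Its boundary is an ellipse around $S_j$. Write $\|\cdot\|_r$ for the supremum over $K_1(r)$, $K_2(r)$, or a product of these, as appropriate.

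Consider triples $(u_1(x),u_2(y),\eta(x,y))$ that are holomorphic on these regions. We require that $u_j$ vanish to second order at infinity, and that $\eta$ vanish when either variable is infinite. Put

$$
\Sigma_1=\Pi_1\big[(y-Y)\eta+Hu_1\big],\qquad\Sigma_2=\Pi_2\big[(x-X)\eta+Hu_2\big].
$$

**Lemma 5.1.** *For all sufficiently small $0<r<r'$ there is a linear operator $\mathcal L$, bounded from $\|\cdot\|_r$ to $\|\cdot\|_{r'}$, such that $(u_1,u_2,\eta)=\mathcal L(\Sigma_1,\Sigma_2)$ for every such triple.*

**Proof.** Let $\mathcal C_j\subset\Gamma$ be the collar around $\gamma_j$ that lies over the interior of the ellipse $\partial K_j(r)$. Outside the two collars define a holomorphic differential by

$$
\omega=-u_1\,dx\ \text{ on }D_1,\qquad
\omega=-\frac{\eta\,dx}{\partial_yH}=\frac{\eta\,dy}{\partial_xH}\ \text{ on }\mathcal O,\qquad
\omega=u_2\,dy\ \text{ on }D_2 .
$$

Write $(y-Y)\eta+Hu_1=\Sigma_1+\alpha$, where $\alpha$ is holomorphic for $x$ inside the ellipse. On both boundary circles of $\mathcal C_1$ we have

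$$
\omega=-(\Sigma_1+\alpha)\,\frac{dx}{\partial_yP}.
$$

By Lemma 4.1, the differential $\alpha\,dx/\partial_yP$ is holomorphic throughout $\mathcal C_1$. In the same way, $\omega-\Sigma_2\,dy/\partial_x\widetilde P$ extends holomorphically to $\mathcal C_2$.

Apply Cauchy's formula on the sphere $\Gamma$ to the complement of the collars. The holomorphic parts drop out. Orienting $\partial\mathcal C_j$ as the boundary of $\mathcal C_j$, we get

$$
\omega(\zeta)=\frac{d\zeta}{2\pi i}\left(\oint_{\partial\mathcal C_1}\frac{\Sigma_1\,dx/\partial_yP}{\zeta'-\zeta}-\oint_{\partial\mathcal C_2}\frac{\Sigma_2\,dy/\partial_x\widetilde P}{\zeta'-\zeta}\right).
$$

This recovers $u_1$ and $u_2$.

To recover $\eta$, take $y\in\partial K_2(r')$. By Lemma 4.1, $H(\cdot,y)$ has the single simple zero $X^*(y)$. The residue of $\eta/H$ there is the value of $\omega/dy$ at the point $(X^*(y),y)$ of $\mathcal O$.

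For $x$ near $S_1$ we have $\eta/H=(\Sigma_1+\alpha)/P-u_1/(y-Y)$. The quotient $\alpha/P$ is holomorphic across $S_1$, because $E\ne0$ near $S_1\times S_2$. Hence

$$
\frac\eta H=\Pi_1\left[\frac{\Sigma_1}P-\frac{u_1}{y-Y}\right]+\frac{\omega/dy}{x-X^*(y)} .
$$

Cauchy's formula in $y$ then gives $\eta$ on $K_1(r')\times K_2(r')$. All these operations are bounded, with an arbitrarily small loss in $r$. **Q.E.D.**

### 5.2 Proof of Theorem 5.1

The scheme of successive improvements follows the one-matrix arguments of [APS, BG]. Put

$$
u_j=\frac1N\operatorname{Tr}\frac1{\,\cdot\,-M_j}-W_j,\qquad
\widehat H=1-\frac1N\operatorname{Tr}\frac1{x-M_1}\frac1{y-M_2},\qquad\eta=\widehat H-H .
$$

In these definitions we replace $M_j$ by $\chi_j(M_j)$. Here $\chi_j$ is a smooth function that equals the identity near $S_j$ and takes values well inside all the ellipses in use. By Proposition 5.1, this replacement and the cutoffs needed in (3-1) cause only exponentially small errors, which we omit.

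Let $F$ be a smooth function of finitely many values of $u_1$ and $u_2$. Apply (3-1) in $M_1$ to $F\cdot(x-M_1)^{-1}(y-M_2)^{-1}$. The computation that gave (3-3) now gives

$$
\Pi_1\,\mathbb E\big[F\,(y-Y+u_1)\widehat H\big]=\frac1{N^2}\sum_i\mathbb E\left[\frac{\partial F}{\partial u_1(x_i)}\,\mathcal D_{x_i}\widehat H\right],\qquad
\mathcal D_{x'}\widehat H=\partial_{x'}\frac{\widehat H(x,y)-\widehat H(x',y)}{x'-x}.
$$

Let $I$ be a list of values of $u_1$ and $u_2$. Take $F$ to be the exponential of a linear combination of them and differentiate in the coefficients. We find that the triple $(\kappa(u_1,I),\kappa(u_2,I),\kappa(\eta,I))$ equals $\mathcal L(\Sigma_1,\Sigma_2)$, where

$$
\Sigma_1=-\kappa(u_1,\eta,I)-\sum_{J\subset I}\kappa(u_1,J)\,\kappa(\eta,I\setminus J)+\frac1{N^2}\sum_{u_1(x_i)\in I}\mathcal D_{x_i}\,\kappa\big(\widehat H,\,I\setminus\{u_1(x_i)\}\big)\tag{5-3}
$$

and $\Sigma_2$ is given by the symmetric formula.

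Let $c_d$ stand for the collection of cumulants with $d$ entries among $u_1,u_2,\eta$, at most one of them being $\eta$. By (5-3), $c_d$ is a bounded linear expression in

$$
c_{d+1},\qquad c_ic_j\quad(i+j=d+1),\qquad N^{-2}c_{d-1}.\tag{5-4}
$$

The last term is absent for $d=1$, and it is $N^{-2}(H+c_1)$ for $d=2$.

*First bounds.* By (2-3), the $k$-th absolute moment of $u_j-\mathbb Eu_j$ is $O(N^{-k})$. Since $\eta$ is bounded, $c_d=O(N^{1-d})$.

Lemma 3.1 gives $c_1\to0$, and (5-4) gives
$$\|c_1\|_{5r/4}\le C\big(\|c_1\|_r^2+N^{-1}\big).$$
Hadamard's three-circle theorem, with the uniform bound on $\|c_1\|_{r/4}$, gives $\|c_1\|_r\le C\|c_1\|_{5r/4}^{3/4}$. Since $c_1\to0$, these two inequalities imply $c_1=O(N^{-1})$.

*Sharp bounds.* Let $\ell_d$ be the supremum of the integers $\ell$ such that $\|c_d\|_r=O(N^{-\ell})$ for all small $r$. We know that $\ell_d\ge\max(1,d-1)$. We claim that $\ell_d\ge2d-2$ for $d\ge2$.

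Suppose not, and let $d\geq 2$ be the first index where this fails. Put $\ell^*=\min_{k\ge d}\ell_k$, so that $\ell^*<2d-2$. Let $k\ge d$ be the largest index with $\ell_k=\ell^*$. Each term in (5-4) for $c_k$ then has exponent larger than $\ell^*$:

- The term $c_{k+1}$ does so by the choice of $k$.
- A product $c_ic_j$ with $\max(i,j)\ge d$ has exponent at least $\ell^*+1$. In any other product $2\le i,j<d$, so the exponent is at least $2k-2$.
- The last term has exponent at least $\ell^*+2$ if $k>d$, and at least $2d-2$ if $k=d$.

This contradiction proves the claim. Then (5-4) also gives $\ell_1\ge2$.

*The expansion.* The quantities $\tilde c_1=N^2c_1$ and $\tilde c_d=N^{2d-2}c_d$, for $d\geq2$, are bounded. For $d\ge2$, (5-4) expresses $\tilde c_d$ through $H$, $\tilde c_2,\dots,\tilde c_{d-1}$, and terms carrying an extra factor $N^{-2}$. It expresses $\tilde c_1$ through $\tilde c_2$ and $N^{-2}\tilde c_1^{\,2}$.

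Suppose that all $\tilde c_d$ have expansions in $N^{-2}$ with error $O(N^{-2m})$. Then $\tilde c_2,\tilde c_3,\dots$ in turn, and finally $\tilde c_1$, have expansions with error $O(N^{-2m-2})$. By induction they expand to all orders. Contour integration against the test functions gives (5-1).

*The covariance.* Take $I=\{u_1(x')\}$, and let $(u_1^0,u_2^0,\eta^0)$ be the limit of $N^2$ times the corresponding triple. By (5-3) it has $\Sigma_1=\mathcal D_{x'}H$ and $\Sigma_2=0$. Hence

$$
(y-Y)\eta^0+H\Big(u_1^0+\frac1{(x-x')^2}\Big)
$$

is holomorphic across $S_1$.

Form the differential $\omega$ of Lemma 5.1, with $u_1^0+(x-x')^{-2}$ in place of $u_1$. It extends across both collars, and its only singularity on $\Gamma$ is a double pole at $x'\in D_1$. It must therefore equal $-\zeta_1'(x')\,d\zeta/(\zeta-\zeta_1(x'))^2$. Restricting to $D_1$ and $D_2$ gives (5-2), the case $j=2$ following by symmetry. **Q.E.D.**

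**Remark 5.1.** The relations (5-3) determine every $C_g$ recursively from the spectral curve. For polynomial potentials they are a form of the loop equations that are solved by residues in [CEO].

### 5.3 Biorthogonal polynomials

**Corollary 5.1.** *Under the assumptions of Theorem 5.1, let $p_n$ and $h_n$ refer to the weight $e^{-N(V_1(x)+V_2(y)-xy)}$ on all of $\mathbb R^2$. Then $h_N/h_{N-1}$ has an asymptotic expansion in powers of $N^{-2}$. Locally uniformly on $\mathbb C\setminus S_1$,*

$$
p_N(x)=\sqrt{\zeta_1'(x)}\;\exp\Big(N\int\ln(x-\lambda)\,d\mu_1(\lambda)\Big)\,(1+o(1)),
$$

*where the root tends to $1$ at infinity. The symmetric statement holds for $q_N$.*

**Proof.** The first claim follows from $h_N/h_{N-1}=\operatorname{Cov}(\operatorname{Tr}M_1,\operatorname{Tr}M_2)$.

For the second, use $p_N(x)=\mathbb E\det(x-M_1)$. By Lemma 2.1, the event $L>R$ contributes negligibly once $R$ is large. By Theorem 5.1, the variable $\operatorname{Tr}\ln(x-M_1)-N\int\ln(x-\lambda)\,d\mu_1$ converges to a centred complex Gaussian. Integrating (5-2) twice from infinity shows that the square of this Gaussian has mean $\ln\zeta_1'(x)$.

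Bound $\ln|x-\cdot|$ above by a Lipschitz function that agrees with it near $S_1$. Then (2-3) and (5-1) show that the normalized determinant is bounded in $L^2$, locally uniformly in $x$. Its expectation therefore converges to $\exp(\frac12\ln\zeta_1'(x))$, and Montel's theorem gives local uniformity. **Q.E.D.**

## A Extreme eigenvalues

The idea of treating the top path as a free path above a deterministic obstacle comes from the tangent method [CS].

**Proof of Proposition 5.1.** By reflection it suffices to consider the largest eigenvalues. Let $\xi^*$ be an admissible minimizer and put $\mathcal A^*=\mathcal A(\xi^*)$. Let

$$
K=\{(x,y)\in[-R,R]^2:\ x\ge b_1+\epsilon\ \text{ or }\ y\ge b_2+\epsilon\},
$$

and let $\mathcal A_K$ be the infimum of $\mathcal A$ over admissible paths with endpoints in $K$. Weak compactness in $H^1$ and Assumption 5.1 give $\mathcal A_K>\mathcal A^*$. It is therefore enough to prove

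$$
h_{N-1}\,\mathbb P_N\big((\xi_N(0),\xi_N(1))\in K\big)\le e^{-N\mathcal A_K+o(N)},\qquad h_{N-1}\ge e^{-N\mathcal A^*-o(N)} .\tag{A-1}
$$

*The upper bound.* By (2-1), the left side of the first inequality equals

$$
\mathbb E_{N-1}\int\mathbf 1\{\xi>\xi_{N-1}\}\,\mathbf 1_K(\xi(0),\xi(1))\prod_{i<N}(\xi(0)-\xi_i(0))(\xi(1)-\xi_i(1))\;e^{-NU_1(\xi(0))-NU_2(\xi(1))}\,\mathcal W(d\xi).
$$

The inner integral is always at most $e^{CN}$. Fix $\delta>0$ and finitely many times, including $0$ and $1$. By Lemma 3.1, the following holds outside an event of probability $e^{-cN^2}$: we have $\xi_{N-1}(s)\ge e(s)-\delta$ at these times, and the product is at most $e^{N(g_1(\xi(0))+g_2(\xi(1))+\delta)}$.

Apply Laplace's method to the resulting finite-dimensional integral. Then let $\delta\to0$ and let the times fill $[0,1]$. The minimizing piecewise linear paths have weak limit points in $H^1$. These are admissible, because weak continuity of $\nu_s$ makes $e$ lower semicontinuous. This proves the first inequality.

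*The lower bound.* Fix small $\theta,\delta>0$, and put $k=\lfloor\delta N\rfloor$, $j=\lfloor\delta^2N\rfloor$ and $m=k+j$. Consider configurations of $N-j$ paths that lie below $\xi^*+\theta$ and whose empirical measures at times $0$ and $1$ are within $O(\delta^2)$ of $\mu_1$ and $\mu_2$. Let $\mathcal Z^*$ be their total unnormalized mass in (2-1).

By Lemma 3.1 and the equicontinuity of $B_s$, the lowest $N-j$ paths under $\mathbb P_N$ form such a configuration with probability tending to $1$. Each of the other $j$ paths contributes a factor at most $e^{CN}$. Hence $\mathcal Z_N\le2e^{CNj}\mathcal Z^*$.

Add $m$ paths to such a configuration, the $i$-th one confined to the tube of radius $\theta/(3m)$ around $\xi^*+\theta(2+i/m)$. The weight of the added paths has three parts.

- By the Cameron–Martin formula and the Brownian small ball estimate, each tube has $\mathcal W$-mass at least $N^{-C}\exp\big(-\frac N2\int\dot\xi^{*2}-Cm^2/(N\theta^2)\big)$.
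- The Vandermonde factors among the new paths are at least $(c\theta)^{m^2}$.
- The potentials and the interaction with the old paths contribute, for each new path, at least $\exp\big(-N[(U_1-g_1)(b_1)+(U_2-g_2)(b_2)+\varepsilon]\big)$.

Here and below $\varepsilon$ denotes a quantity that tends to $0$ when we let $N\to\infty$, then $\delta\to0$, then $\theta\to0$. Since $j/k\to0$ in this limit, we obtain

$$
\mathcal Z_{N+k}/\mathcal Z_N\ge e^{-Nk(\mathcal A^*+\varepsilon)}.
$$

On the other hand, Proposition 2.2 gives $\mathcal Z_{N+k}/\mathcal Z_N\le h_{N-1}^k\,R^{k(k+1)}$. Taking $k$-th roots proves the second inequality in (A-1). **Q.E.D.**

## B Convex potentials

**Lemma B.1.** *Let Assumption 4.1 hold, and suppose that each $U_j$ is convex on $(-\infty,a_j]$ and on $[b_j,\infty)$. Then Assumption 5.1 holds.*

**Proof.** Let $(x_0,y_0)=(b_1,Y(b_1))$. The function $\psi=\arg(y-y_0)-\arg(x-x_0)$ is harmonic on $\mathcal O^+$, with values in $(0,2\pi)$. The boundary of $\mathcal O^+$ was described in the proof of Theorem 4.1. At each boundary point other than $(x_0,y_0)$, one of $x-x_0$ and $y-y_0$ is real and negative. The maximum principle gives $\psi\ge\pi$.

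It follows that $(1-s)(x-x_0)+s(y-y_0)\le0$ whenever this number is real. By Theorem 3.3, $e(s)\le(1-s)b_1+sY(b_1)$. Symmetrically, $e(s)\le(1-s)X(b_2)+sb_2$.

Let $\xi^*$ be the least concave majorant of $e$. Its endpoints are $b_1$ and $b_2$, and its slopes lie between $b_2-X(b_2)$ and $Y(b_1)-b_1$.

Let $\xi$ be admissible, with endpoints $x$ and $y$. Replacing $\xi$ by its least concave majorant does not increase $\mathcal A$, so we may assume $\xi\ge\xi^*$. Integration by parts gives

$$
\frac12\int\big(\dot\xi^{\,2}-\dot\xi^{*2}\big)\ge\int\dot\xi^*(\dot\xi-\dot\xi^*)\ge-(Y(b_1)-b_1)(x-b_1)-(X(b_2)-b_2)(y-b_2).
$$

The function $U_1-g_1$ is strictly convex on $[b_1,\infty)$, with derivative $Y(b_1)-b_1$ at $b_1$. The same holds for $U_2-g_2$ with $X$ and $b_2$. Hence $\mathcal A(\xi)>\mathcal A(\xi^*)$ unless $(x,y)=(b_1,b_2)$. The reflected model is treated in the same way. **Q.E.D.**

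**Proposition B.1.** *Suppose that Assumption 2.1 holds and that $V_j''\ge c_j>0$ with $c_1c_2>1$. Then the conclusions of Theorems 4.1 and 5.1 and of Corollary 5.1 hold.*

**Proof.** The rescaling $(M_1,M_2)\to(tM_1,M_2/t)$ preserves the conclusions, so we may assume $c_1=c_2=c>1$. Then $U_1,U_2$ are convex, and by Lemma B.1 it remains to verify Assumption 4.1.

By the Brascamp–Lieb inequality [BL], the function whose gradient is $\mathbb E[M_2\mid M_1]$ has Hessian between $0$ and $1/c$. So the eigenvalues of $\mathbb E[M_2\mid M_1]$ are a $1/c$-Lipschitz function of those of $M_1$. In the limit, $\int\xi\,\sigma_1(d\xi\mid x)$ agrees $\mu_1$-almost everywhere with a $1/c$-Lipschitz function $m(x)$ on $\mathbb R$.

Put $q=V_1'-m$, so that $q'\ge c-1/c>0$. The leading term of (3-2) as $z\to\infty$, with $s=1$, gives $W_1(x+i0)+W_1(x-i0)=q(x)$ on $S_1$.

In a gap of $S_1$, the function $q-2W_1$ would be strictly increasing. By Theorem 3.1 it would also vanish at both ends of the gap. Hence $S_1=[a_1,b_1]$. The bounded solution of the singular integral equation is

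$$
\rho_1(x)=\frac{\sqrt{(x-a_1)(b_1-x)}}{2\pi^2}\int_{a_1}^{b_1}\frac{q(x)-q(t)}{x-t}\,\frac{dt}{\sqrt{(t-a_1)(b_1-t)}}\ \ge\ \frac{c-1/c}{2\pi}\sqrt{(x-a_1)(b_1-x)} .
$$

The same argument applies to $\rho_2$. **Q.E.D.**

## References

[APS] S. Albeverio, L. Pastur, M. Shcherbina, On the $1/n$ expansion for some unitary invariant ensembles of random matrices, *Comm. Math. Phys.* 224 (2001).

[BAG] G. Ben Arous, A. Guionnet, Large deviations for Wigner's law and Voiculescu's non-commutative entropy, *Probab. Theory Related Fields* 108 (1997).

[BGS1] M. Bertola, M. Gekhtman, J. Szmigielski, The Cauchy two-matrix model, *Comm. Math. Phys.* 287 (2009).

[BGS2] M. Bertola, M. Gekhtman, J. Szmigielski, Cauchy biorthogonal polynomials, *J. Approx. Theory* 162 (2010).

[Bi] P. Biane, On the free convolution with a semi-circular distribution, *Indiana Univ. Math. J.* 46 (1997).

[BG] G. Borot, A. Guionnet, Asymptotic expansion of $\beta$ matrix models in the one-cut regime, *Comm. Math. Phys.* 317 (2013).

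[BGK] G. Borot, A. Guionnet, K. Kozlowski, Large-$N$ asymptotic expansion for mean field models with Coulomb gas interaction, *Int. Math. Res. Not.* (2015).

[BL] H. Brascamp, E. Lieb, On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems, *J. Funct. Anal.* 22 (1976).

[CEO] L. Chekhov, B. Eynard, N. Orantin, Free energy topological expansion for the 2-matrix model, *JHEP* 12 (2006) 053.

[CS] F. Colomo, A. Sportiello, Arctic curves of the six-vertex model on generic domains: the tangent method, *J. Stat. Phys.* 164 (2016).

[DKM] P. Deift, T. Kriecherbauer, K. McLaughlin, New results on the equilibrium measure for logarithmic potentials in the presence of an external field, *J. Approx. Theory* 95 (1998).

[DKMVZ] P. Deift, T. Kriecherbauer, K. McLaughlin, S. Venakides, X. Zhou, Uniform asymptotics for polynomials orthogonal with respect to varying exponential weights, *Comm. Pure Appl. Math.* 52 (1999).

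[DK] M. Duits, A. Kuijlaars, Universality in the two-matrix model: a Riemann–Hilbert steepest-descent analysis, *Comm. Pure Appl. Math.* 62 (2009).

[DKMo] M. Duits, A. Kuijlaars, M. Y. Mo, The Hermitian two matrix model with an even quartic potential, *Mem. Amer. Math. Soc.* 217 (2012).

[EM] N. Ercolani, K. McLaughlin, Asymptotics and integrable structures for biorthogonal polynomials associated to a random two-matrix model, *Physica D* 152–153 (2001).

[Ey] B. Eynard, Large $N$ expansion of the 2-matrix model, *JHEP* 01 (2003) 051.

[EO] B. Eynard, N. Orantin, Mixed correlation functions in the 2-matrix model, and the Bethe ansatz, *JHEP* 08 (2005) 028.

[FG] A. Figalli, A. Guionnet, Universality in several-matrix models via approximate transport maps, *Acta Math.* 217 (2016).

[Gu] A. Guionnet, First order asymptotics of matrix integrals; a rigorous approach towards the understanding of matrix models, *Comm. Math. Phys.* 244 (2004).

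[GM] A. Guionnet, E. Maurel-Segala, Second order asymptotics for matrix models, *Ann. Probab.* 35 (2007).

[GZ] A. Guionnet, O. Zeitouni, Large deviations asymptotics for spherical integrals, *J. Funct. Anal.* 188 (2002); addendum, 216 (2004).

[KR] S. Karlin, Y. Rinott, Classes of orderings of measures and related correlation inequalities I, *J. Multivariate Anal.* 10 (1980).

[Ma] A. Matytsin, On the large-$N$ limit of the Itzykson–Zuber integral, *Nuclear Phys. B* 411 (1994).

[MS] E. Maurel-Segala, High order expansion of matrix models and enumeration of maps, arXiv:math/0608192.

[Ne] C. Newman, Normal fluctuations and the FKG inequalities, *Comm. Math. Phys.* 74 (1980).
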